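\documentclass{amsart}
\usepackage{amssymb}

\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\CI{C^\infty}
\newcommand\pa{\partial}
\newcommand\cH{\mathcal{H}}
\newcommand\cP{\mathcal{P}}
\newcommand\cU{\mathcal{U}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cG{\mathcal{G}}
\newcommand\Op{\operatorname{Op}}
\newcommand\dist{\operatorname{dist}}
\newcommand\dive{\operatorname{div}}
\newcommand\curl{\operatorname{curl}}
\newcommand\im{\operatorname{Im}}
\newcommand\re{\operatorname{Re}}
\newcommand\ip[2]{\langle #1,#2\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Radial sinks and rotating fluids]
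{Radial sinks and the incompleteness of inertial modes in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectrum of the Poincar\'e operator, which governs small oscillations of
a rotating incompressible fluid, is studied in smooth bounded domains of
$\RR^3$. In an ellipsoid its eigenfunctions, the inertial modes, are known to
be complete. We show that this is exceptional. There is an interval of
absolutely continuous spectrum, of infinite multiplicity, in every spherical
shell and in a $C^1$ open and dense set of smooth domains. The same holds in a
$\CI$ open and dense set of strictly convex bodies of revolution.

The continuous spectrum comes from radial sinks of the ray dynamics. A sink
need not be Lagrangian, or even a manifold, and nothing is assumed about the
other rays. We also treat the viscous problem with the no-slip condition. At
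every frequency with a sink there are smooth forces for which the rate of
dissipation stays between two positive constants as the viscosity tends to
zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the linearized motion of an incompressible fluid which
fills a uniformly rotating container. The container is a bounded connected
open set $\Omega\subset\RR^3$ with smooth boundary and outward unit normal $n$.
With $e=(0,0,1)$, and in suitable units, the velocity satisfies
\begin{equation}\label{euler}
\pa_tu+e\times u+\nabla p=0,\qquad \dive u=0,\qquad n\cdot u|_{\pa\Omega}=0.
\end{equation}
Let $\cH\subset L^2(\Omega;\CC^3)$ be the space of divergence-free fields
tangent to the boundary, and let $\Pi$ be the orthogonal projection onto it.
Then \eqref{euler} reads $i\pa_tu=\cP u$, where the \emph{Poincar\'e operator}
\[
\cP u=-\Pi(ie\times u)
\]
is bounded and self-adjoint on $\cH$. Its eigenfunctions are the
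\emph{inertial modes}. Whether a general motion can be expanded in these modes
is a classical question, discussed in Greenspan's book \cite{Gr}. It is
equivalent to Sobolev's question of whether all solutions of \eqref{euler} are
almost periodic.

At a frequency $0<\omega<1$ the pressure satisfies a hyperbolic equation in
$\Omega$. Its rays make a fixed angle with $e$, so they are not reflected
specularly, and the wave number changes at each reflection. A family of rays
may therefore be trapped while its wave number grows exponentially. Such a
family approaches a radial sink at fibre infinity.

Our focus on sinks follows the work of Hassell, Melrose and Vasy \cite{HMV} on
potentials of order zero. They showed that the $L^2$ scattering channels are
carried by the sinks among the radial points, even though these are isolated
points and not Lagrangian submanifolds. Their method has three steps.
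Outgoing solutions are analyzed microlocally at the sink, using commutants
adapted to the flow. They are then turned into global solutions with a smooth
error. Finally their $L^2$ content is read off from a boundary pairing. Our
argument has analogous steps for the ray dynamics in $\Omega$.

\subsection{Previous results}

The spectrum of $\cP$ is $[-1,1]$; see Ralston \cite{Ra}. The inertial modes
are complete in a ball, by Ivers, Jackson and Winch \cite{IJW}, and in any
ellipsoid, by Backus and Rieutord \cite{BR}. Their distribution in an
ellipsoid was found by Colin de Verdi\`ere and Vidal \cite{CV}.

For a spherical shell the opposite has been expected since the work of
Stewartson and Rickard \cite{SR}. Rieutord, Georgeot and Valdettaro \cite{RGV}
described the attracting rays in a shell and studied the associated singular
motions, numerically and by formal asymptotics. Ogilvie \cite{Og} argued, also
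by formal asymptotics, that an attractor leads to a rate of dissipation
independent of the viscosity.

The rigorous theory of attractors is mainly two-dimensional, going back to
\cite{Ra}. Colin de Verdi\`ere and Saint-Raymond \cite{CS} and Dyatlov and
Zworski \cite{DZ} treated operators of order zero on closed surfaces. Colin de
Verdi\`ere \cite{C} extended the spectral theory on closed manifolds, assuming
a global escape function. Galkowski and Zworski \cite{GZ} studied viscosity
limits on tori. Dyatlov, Wang and Zworski \cite{DWZ} proved absolute
continuity for planar domains whose billiard map is Morse--Smale. In three
dimensions, solutions which are not almost periodic are known in special
domains, such as the domains with edges of Troitskaya \cite{Tr}. We know of no
earlier proof of continuous spectrum for a shell, or for an open set of
domains in $\RR^3$.

\subsection{Results and structure of the paper}

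Theorem~\ref{thm:main} states that $\cP$ has an interval of absolutely
continuous spectrum of infinite multiplicity, so that the inertial modes are
incomplete, in the following cases.
\begin{itemize}
\item $\Omega$ is any spherical shell, or is $C^1$ close to one.
\item $\Omega$ belongs to a certain open and dense subset of the set of all
smooth bounded domains, with the $C^1$ topology.
\item $\Omega$ belongs to a certain open and dense subset of the set of
strictly convex bodies of revolution, with the $\CI$ topology. In particular
there are such domains arbitrarily $\CI$ close to the ball.
\end{itemize}
In these domains the dissipation of the viscous problem does not vanish in the
inviscid limit, for suitable smooth forces (Theorem~\ref{thm:visc}).

Sinks are defined in Section~\ref{sec:rays}. In Section~\ref{sec:par} the
problem near a sink is reduced to a Fourier integral operator on $\pa\Omega$.
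In Section~\ref{sec:out} we construct outgoing solutions, estimate them in the
critical Besov space, and compute their flux. No normal form is used. The fine
anisotropic regularity given by the test modules of \cite{HMV} is not needed
either, since one family of commutants gives the required estimate. In
Section~\ref{sec:quasi} the solutions are cut off at a finite wave number. A
single pairing inequality then gives both the spectral result
(Section~\ref{sec:ac}) and the viscous one (Section~\ref{sec:visc}). It
requires no information on glancing rays or critical latitudes. Sinks are
exhibited in Section~\ref{sec:ex}. Those found in generic domains are
isolated, and are of the oscillator type studied in \cite{HMV}.

We do not prove density in the $\CI$ topology without symmetry, nor do we
exclude singular spectrum. In the viscous problem we obtain two-sided bounds
for an infinite-dimensional family of forces, but not the existence of a
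limit.

\subsection{Notation}

Inner products are linear in the first argument, and $\gamma$ denotes
restriction to $\pa\Omega$. We write $\Psi^m$ for the pseudodifferential
operators of order $m$ on $\pa\Omega$, and $|D|=(-\Delta_{\pa\Omega})^{1/2}$.
The sign $\equiv$ means equality modulo an operator which maps distributions
on $\pa\Omega$ continuously into $\CI(\pa\Omega)$ or $\CI(\overline\Omega)$.
Closures of conic sets are taken in $T^*\pa\Omega\setminus0$.

We use the sharp G\aa rding inequality and the calculus of Fourier integral
operators associated with canonical graphs, including Egorov's theorem and
Sobolev continuity \cite[\S18.1, \S25.3]{Ho}. The estimates in these results
are uniform on bounded sets of symbols.

\section{Rays and sinks}\label{sec:rays}

Fix $0<\omega<1$. The Hermitian matrix $M=\omega+ie\times{}$ is invertible,
and $\cP-\omega=-\Pi M$ on $\cH$. Its inverse is
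\[
K=G+\frac{i}{1-\omega^2}\,e\times{},\qquad
G=\operatorname{diag}\Big(\frac{-\omega}{1-\omega^2},
\frac{-\omega}{1-\omega^2},\frac1\omega\Big).
\]
For a scalar function $q$ put
\[
Lq=\dive(K\nabla q)=\dive(G\nabla q),\qquad Bq=\gamma(n\cdot K\nabla q).
\]
If $q\in\CI(\overline\Omega)$, then
\begin{equation}\label{green}
\ip{Bq}{\gamma q}_{\pa\Omega}-\ip{Lq}{q}_\Omega=\ip{K\nabla q}{\nabla q}\in\RR.
\end{equation}
Moreover $u=\Pi K\nabla q$ satisfies
\begin{equation}\label{leray}
u=K\nabla q-\nabla\phi,\qquad(\cP-\omega)u=\Pi M\nabla\phi,
\end{equation}
where $\Delta\phi=Lq$ and $\pa_n\phi=Bq$. So we look for singular $q$ such that
$Lq$ and $Bq$ are smooth.

The symbol of $-L$ is
\[
Q(\xi)=\xi\cdot G\xi=\frac{\xi_3^2-\omega^2|\xi|^2}{\omega(1-\omega^2)}.
\]
A null covector $\xi$, meaning one with $Q(\xi)=0$, travels along a straight
line in the direction $G\xi$. This line makes the angle $\arcsin\omega$ with
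the vertical.

Call $\rho=(x,\xi')\in T^*\pa\Omega\setminus0$ \emph{hyperbolic} if
$Q(n(x))\ne0$ and the line $\xi'+\RR n$ contains two distinct null covectors
$\xi^\pm$. They can be labelled so that
\begin{equation}\label{roots}
n\cdot K\xi^\pm=\pm d+i\tau,\qquad d=n\cdot G\xi^+>0,\quad
\tau=\frac{n\cdot(e\times\xi')}{1-\omega^2}.
\end{equation}
Thus $\xi^+$ arrives at the boundary and $\xi^-$ departs from it.

A hyperbolic point is \emph{regular} if the ray from $x$ in the direction
$G\xi^-$ first meets $\pa\Omega$ transversally, at a point $y$ with
$Q(n(y))\neq0$. We then set $b(\rho)=(y,\xi^-|_{T_y\pa\Omega})$, which is
again hyperbolic. The regular points form an open conic set. On it the billiard
map $b$ is an injective homogeneous canonical transformation. We use the same
letter for the induced map on the cosphere bundle $S^*\pa\Omega$, and write
$|\rho|=|\xi'|$.

\begin{Def}\label{def:sink}
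The domain $\Omega$ \emph{has a sink at the frequency $\omega$} if there are a
nonempty open cone $\cU\subset T^*\pa\Omega\setminus0$ and an integer $j\ge1$
such that all points of $\overline\cU$ are regular and
\[
b(\overline\cU)\subset\cU,\qquad|b^j(\rho)|>|\rho|\quad\text{for }
\rho\in\overline\cU.
\]
\end{Def}

\begin{lemma}\label{lem:sink}
Suppose that $\Omega$ has a sink at $\omega$.
\begin{enumerate}
\item Every smooth domain sufficiently $C^1$ close to $\Omega$ has a sink at
every frequency sufficiently close to $\omega$.
\item There are an open cone $\cU'\supset\overline\cU$ whose closure consists
of regular points, a number $\Lambda>1$, and a smooth positive function $N$ on
$T^*\pa\Omega\setminus0$, homogeneous of degree one, such that
\[
b(\overline{\cU'})\subset\cU,\qquad N\circ b\ge\Lambda N\ \text{ on }
\overline{\cU'}.
\]
\item The open cone $\cU\setminus b(\overline{\cU'})$ is not empty.
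\end{enumerate}
\end{lemma}

\begin{proof}
Identify nearby boundaries by diffeomorphisms $C^1$ close to the identity. The
definition of $b$ involves only $\omega$, the boundary and its normal. On a
compact set of regular points, a small change in these data preserves
regularity and changes $b$ uniformly little. This gives (1).

For (2), take $N(\rho)=\prod_{i=0}^{j-1}|b^i(\rho)|^{1/j}$ near $\overline\cU$,
and extend it.

If (3) failed, $\cU$ would be both open and closed. It would then contain all
nonzero covectors over some component of $\pa\Omega$. But $n_3$ takes the
values $\pm1$ on each component, hence also the value $\omega$, and at such a
point $Q(n)=0$.
\end{proof}

From here to the end of Section~\ref{sec:quasi} we fix a sink, together with
$\cU'$, $N$ and $\Lambda$.

\section{The reflection operator}\label{sec:par}

Choose an invertible, self-adjoint, elliptic $A\in\Psi^{-1/2}$ with principal
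symbol $(d/(d^2+\tau^2))^{1/2}$ on $\overline{\cU'}$. Choose $\Theta\in\Psi^0$,
microsupported in $\cU'$ and microlocally the identity near $\overline\cU$,
with principal symbol $0\le\theta\le1$.

The operator $E$ below sends a wave across the container. The operator $E^0$
launches the same wave but absorbs it on the way.

\begin{prop}\label{prop:par}
There are operators $E,E^0:H^s(\pa\Omega)\to H^{s+1/2}(\Omega)$, $s\ge-\frac12$,
with the following properties.
\begin{enumerate}
\item The boundary operators $\gamma E$, $\gamma E^0$ have order $-\frac12$,
and $\gamma\nabla E$, $\gamma\nabla E^0$ have order $\frac12$.
\item $LE\equiv0$ and $LE^0\equiv F$. Here $F$ maps $H^s(\pa\Omega)$ to
$H^{s-1/2}(\RR^3)$ for all $s\in\RR$, and its values are supported in a fixed
compact subset of $\Omega$.
\item We have
\[
ABE\equiv\Theta-V,\qquad ABE^0\equiv\Theta,\qquad A^{-1}\gamma E\equiv Y+V_1.
\]
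Here $V$ and $V_1$ are Fourier integral operators of order zero associated
with $b|_{\cU'}$, and the principal symbol of $Y\in\Psi^0$ has imaginary part
$\theta$.
\item If $C\in\Psi^m$ has principal symbol $c$, then $V^*CV\in\Psi^m$ has
principal symbol $\theta^2\,c\circ b$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\rho_0\in\overline{\cU'}$, and let its chord run from $x_0$ to $y_0$.
Parametrize the relevant half of the null cone by
$\xi(\eta)=(\eta,\pm\omega(1-\omega^2)^{-1/2}|\eta|)$, $\eta\in\RR^2$, and put
\[
Wa(x)=(2\pi)^{-2}\int e^{ix\cdot\xi(\eta)}\,\widehat a(\eta)\,d\eta,
\]
with a cutoff inserted near $\eta=0$. Then $LW=0$, and $W$ maps $H^s(\RR^2)$ to
$H^s_{\mathrm{loc}}(\RR^3)$. The singularities of $Wa$ lie on the rays through
those of $a$.

Restrict $x$ to $\pa\Omega$. A tangent vector lies in the kernel of the mixed
Hessian of the phase exactly when it is parallel to $G\xi$. By transversality,
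the restrictions $\gamma_0W$ and $\gamma_1W$ to neighbourhoods of $x_0$ and
$y_0$ are therefore, microlocally, elliptic Fourier integral operators of order
zero associated with canonical graphs. Let $B_0W$ and $B_1W$ be the
corresponding parts of $BW$. Their amplitudes carry the extra factors
$in\cdot K\xi^-=-\tau-id$ and $in\cdot K\xi^+=-\tau+id$ respectively, so they
are elliptic of order one. With inverses understood microlocally,
\[
T=-AB_1W(AB_0W)^{-1}
\]
is an operator of order zero associated with $b$. Its definition does not
depend on $\rho_0$, so these operators agree microlocally on overlaps.

Choose $\vartheta\in\CI_c(\RR^3)$ equal to $1$ near the closed chord. Take its
support so thin that the line through the chord meets
$\overline\Omega\cap\operatorname{supp}\vartheta$ only in the chord. Choose
also $\vartheta^0$, equal to $1$ near $x_0$ and supported in a small ball about
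$x_0$. For $\rho$ in a small cone about $\rho_0$, the line of $\rho$ then meets
$\overline\Omega\cap\operatorname{supp}\vartheta$ only where $\vartheta$ is
identically $1$. It meets $\overline\Omega\cap\operatorname{supp}d\vartheta^0$
only in a fixed compact subset of $\Omega$.

Write $\Theta\equiv\sum\Theta_l$, with each term microsupported in such a
cone, and set
\[
E=\sum_l\vartheta_lW_l(AB_0W_l)^{-1}\Theta_l,\qquad
E^0=\sum_l\vartheta^0_lW_l(AB_0W_l)^{-1}\Theta_l,\qquad V=T\Theta.
\]
The mapping properties, (1), and the first two identities in (3) follow at
once. Part (2) follows from $L\vartheta W=[L,\vartheta]W$ and the choice of the
cutoffs.

The operators $Y_i=A^{-1}\gamma_iW(AB_iW)^{-1}$, $i=0,1$, are
pseudodifferential of order zero. Their principal symbols are
\[
\frac{d^2+\tau^2}{d}\cdot\frac1{-\tau-id}\qquad\text{and}\qquad
\frac{d^2+\tau^2}{d}\cdot\frac1{-\tau+id},
\]
with imaginary parts $1$ and $-1$. This gives the last identity in (3).

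Finally apply \eqref{green} to $q=\vartheta W(AB_0W)^{-1}k$, with $k$ smooth
and microlocalized in one small cone. Since $x_0\ne y_0$, the quantity
\[
\im\ip{k}{Y_0k}+\im\ip{Tk}{Y_1Tk}
\]
is the quadratic form of a smoothing operator. Hence $T^*T$ has principal
symbol $1$, and (4) follows from Egorov's theorem.
\end{proof}

The proposition remains true if a smoothing operator is added to $V$. Note
also that $(1-\Theta)V\equiv0$, because $b(\overline{\cU'})\subset\cU$.

\section{Outgoing solutions and their flux}\label{sec:out}

We now solve
\begin{equation}\label{coh}
k-Vk=w,\qquad w\in\CI(\pa\Omega).
\end{equation}
Fix $\chi\in\CI_c([0,\infty))$ equal to $1$ near $0$, and write
$\chi_\lambda=\chi(|D|/\lambda)$ for $\lambda\ge1$. The first lemma is the
escape function argument familiar from \cite{FRS}.

\begin{lemma}\label{lem:inv}
After a smoothing operator has been added to $V$, the operator $1-V$ is
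invertible on $H^{-1/2}(\pa\Omega)$.
\end{lemma}

\begin{proof}
Let $Z\in\Psi^{-1/2}$ be invertible, with principal symbol $N^{-1/2}$, and put
$X=ZVZ^{-1}$. The principal symbol of $X^*X$ is
$\theta^2N/(N\circ b)\le\Lambda^{-1}$. So $X^*X$ is bounded above by
$\Lambda^{-1}$ plus a compact operator, and
$\|X(1-\chi_\lambda)\|_{L^2\to L^2}<1$ for large $\lambda$, provided we take
$0\le\chi\le1$. Replace $V$ by $Z^{-1}X(1-\chi_\lambda)Z$ for one such
$\lambda$.
\end{proof}

We keep this $V$, and let $k=(1-V)^{-1}w$. The next lemma is a positive
commutator estimate at the threshold order. It is a discrete counterpart of the
radial estimates of \cite{Me,HMV}.

\begin{lemma}\label{lem:besov}
For $w\in\CI(\pa\Omega)$ and $\lambda\geq1$,
\begin{gather}
\|\chi_\lambda k\|_{H^s}\le C_s\lambda^s\quad(s>0),\qquad
\|(1-\chi_\lambda)k\|_{H^s}\le C_s\lambda^s\quad(s<0),\label{besov}\\
\|[V,\chi_\lambda]k\|_{H^s}\le C_s\lambda^s\quad(s\in\RR).\label{comm}
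\end{gather}
\end{lemma}

\begin{proof}
Let $\zeta$ be smooth and nonincreasing, equal to $1$ on $[0,\Lambda^{1/2}]$
and to $0$ on $[\Lambda,\infty)$. Let $X_\lambda$ be a symmetric quantization
of $\zeta(N/\lambda)$. This is a family of smoothing operators, bounded in
$\Psi^0$. By \eqref{coh},
\[
\ip{(X_\lambda-V^*X_\lambda V)k}{k}
=2\re\ip{X_\lambda w}{k}-\ip{X_\lambda w}{w}=O(1).
\]
Up to a bounded family in $\Psi^{-1}$, the operator on the left has the symbol
\[
a_\lambda=\zeta(N/\lambda)-\theta^2\zeta(N\circ b/\lambda).
\]
As $k\in H^{-1/2}$, it follows that $\ip{\Op(a_\lambda)k}{k}=O(1)$.

By Lemma~\ref{lem:sink}(2), $a_\lambda\ge0$ everywhere, and $a_\lambda=1$ where
$\lambda\le N\le\Lambda^{1/2}\lambda$. Let $\psi\in\CI_c((0,\infty))$ with
$0\le\psi\le1$. For large $\lambda$, the sum of $a_{\Lambda^{l/2}\lambda}$ over
a fixed finite range of integers $l$ dominates $\psi(|\xi'|/\lambda)^2$. The
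sharp G\aa rding inequality now gives
\[
\|\psi(|D|/\lambda)k\|^2\le C+C\|k\|^2_{H^{-1/2}}.
\]
Summing over dyadic blocks proves \eqref{besov}.

For \eqref{comm}, write
\[
[V,\chi_\lambda]k=V\chi_\lambda k-\chi_\lambda(k-w)
=-V(1-\chi_\lambda)k+(1-\chi_\lambda)(k-w).
\]
Use the first expression for $s>0$ and the second for $s<0$. The case $s=0$
follows by interpolation.
\end{proof}

Set $q=Ek\in L^2(\Omega)$. By Proposition~\ref{prop:par} and \eqref{coh},
\begin{equation}\label{smootherr}
Lq=R_1k,\qquad ABq=\Theta w+R_2k,
\end{equation}
with $R_1$ and $R_2$ smoothing. So $Lq$ and $Bq$ are smooth, and we may define
the \emph{flux}
\begin{equation}\label{flux}
\Phi(w)=-\im\big(\ip{Bq}{\gamma q}_{\pa\Omega}-\ip{Lq}{q}_\Omega\big).
\end{equation}
This is a Hermitian form in $w$. By \eqref{green} it would vanish if $q$ were
smooth.

\begin{lemma}\label{lem:flux}
There are subspaces of $\CI(\pa\Omega)$, of arbitrarily large finite
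dimension, on which $\Phi$ is positive definite.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sink}(3) there are an open set $O\subset\pa\Omega$ and a real
$S\in\CI(O)$ such that the graph of $dS$ lies in
$\cU\setminus b(\overline{\cU'})$. For $a\in\CI_c(O)$ put $w_m=ae^{imS}$, and
let $k_m$, $q_m$ be the corresponding solutions.

As $m\to\infty$, $w_m\to0$ in $H^{-1/2}$, and hence so does $k_m$. The terms in
\eqref{flux} which contain $R_1k_m$ or $R_2k_m$ therefore tend to zero. Also
\[
A^{-1}\gamma q_m=Yw_m+V_2k_m,\qquad V_2\equiv YV+V_1.
\]
The operator $V_2$ is associated with $b|_{\cU'}$, and the graph of $dS$ avoids
$b(\overline{\cU'})$. So $V_2^*\Theta w_m\to0$ in $\CI$. Consequently
\[
\Phi(w_m)=-\im\ip{\Theta w_m}{Yw_m}+o(1)\longrightarrow\|a\|^2_{L^2}.
\]
Now let $a$ range over a finite-dimensional space, and take $m$ large.
\end{proof}

\section{From outgoing solutions to velocity fields}\label{sec:quasi}

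The field $K\nabla q$ has infinite energy, so we cut it off at wave number
$\lambda$. A cutoff made on the boundary alone would leave too large an error.
The wave which is removed must be absorbed along a chord, and this is the
purpose of $E^0$.

\begin{prop}\label{prop:quasi}
There is a linear map $w\mapsto g$ from $\CI(\pa\Omega)$ to
$\cH\cap\CI(\overline\Omega)$ with the following property. For each $w$ there
are fields $u_\lambda\in\cH\cap\CI(\overline\Omega)$, $\lambda\ge1$, such that
\begin{gather}
\|u_\lambda\|_{H^j(\Omega)}+\|\gamma u_\lambda\|_{H^j(\pa\Omega)}
\le C_j\lambda^{j+1/2},\qquad j=0,1,2,\label{q1}\\
(\cP-\omega)u_\lambda=g+\Pi r_\lambda,\qquad
\|r_\lambda\|_{L^2(\Omega)}+\lambda\|r_\lambda\|_{H^{-1}(\Omega)}
\le C\lambda^{-1/2},\label{q2}\\
\im\ip{g}{u_\lambda}\longrightarrow-\Phi(w)\quad\text{as }\lambda\to\infty.
\label{q3}
\end{gather}
\end{prop}

\begin{proof}
Put $e_\lambda=[V,\chi_\lambda]k$ and
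\[
q_\lambda=E\chi_\lambda k+E^0e_\lambda\in\CI(\overline\Omega),\qquad
u_\lambda=\Pi K\nabla q_\lambda=K\nabla q_\lambda-\nabla\phi_\lambda.
\]
By Lemma~\ref{lem:besov}, any smoothing operator applied to $e_\lambda$ or to
$(1-\chi_\lambda)k$ gives $O(\lambda^{-\infty})$ in $\CI$. We also have
\[
(\Theta-V)\chi_\lambda k+\Theta e_\lambda
=\Theta\chi_\lambda w-(1-\Theta)V\chi_\lambda k,
\]
and $(1-\Theta)V$ is smoothing. Hence
\[
Bq_\lambda=Bq+O(\lambda^{-\infty}),\qquad
Lq_\lambda=Lq+Fe_\lambda+O(\lambda^{-\infty}),
\]
with the remainders measured in $\CI$. Moreover
$\|Fe_\lambda\|_{H^s}\le C_s\lambda^{s+1/2}$ for every real $s$.

Let $\kappa\in\CI_c(\Omega)$ equal $1$ near the compact set in
Proposition~\ref{prop:par}(2). Let $\phi'_\lambda$ be $\kappa$ times the
Newtonian potential of $Fe_\lambda$. Then
\[
\Delta\phi'_\lambda=Fe_\lambda+O(\lambda^{-\infty}),\qquad
\|\nabla\phi_\lambda'\|_{H^s(\RR^3)}\le C_s\lambda^{s-1/2}.
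\]
So $\phi_\lambda-\phi'_\lambda$ solves a Neumann problem with data
$(Lq,Bq)+O(\lambda^{-\infty})$. The limiting data are therefore compatible. Let
$\phi\in\CI(\overline\Omega)$ solve $\Delta\phi=Lq$, $\pa_n\phi=Bq$. Then
\[
\nabla\phi_\lambda=\nabla\phi+\nabla\phi'_\lambda+O(\lambda^{-\infty})
\quad\text{in }\CI(\overline\Omega).
\]

Define $g=\Pi M\nabla\phi$ and $r_\lambda=M\nabla(\phi_\lambda-\phi)$. Then
\eqref{q2} follows from \eqref{leray}. The bounds \eqref{q1} follow from
Proposition~\ref{prop:par} and Lemma~\ref{lem:besov} with $s=j+\frac12$, since
$\phi'_\lambda$ vanishes near the boundary.

Finally, as $M$ is Hermitian and $MK=1$,
\begin{align*}
\ip{g}{u_\lambda}&=\ip{\nabla\phi}{\nabla q_\lambda}
-\ip{M\nabla\phi}{\nabla\phi_\lambda}\\
&=\ip{Bq}{\gamma q_\lambda}_{\pa\Omega}-\ip{Lq}{q_\lambda}_\Omega
-\ip{M\nabla\phi}{\nabla\phi_\lambda}.
\end{align*}
The last term has a real limit. Since $\chi_\lambda k\to k$ and
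$e_\lambda\to0$ in $H^{-1/2}$, we have $q_\lambda\to q$ and
$\gamma q_\lambda\to\gamma q$ in $L^2$. This proves \eqref{q3}.
\end{proof}

We call $g$ a \emph{radiating force} at the frequency $\omega$ if it arises in
this way from some $w$ with $\Phi(w)>0$. Such a $g$ is nonzero, by \eqref{q3}.
So Lemma~\ref{lem:flux} gives the following.

\begin{cor}\label{cor:rad}
At a frequency with a sink there are subspaces of
$\cH\cap\CI(\overline\Omega)$, of arbitrarily large finite dimension, all of
whose nonzero elements are radiating forces.
\end{cor}

\section{Absolutely continuous spectrum}\label{sec:ac}

\begin{lemma}\label{lem:res}
If $g$ is a radiating force at $\omega$, there is $C\geq1$ such that
\[
C^{-1}\le\epsilon\|(\cP-\omega-i\epsilon)^{-1}g\|^2\le C
\]
for all sufficiently small $\epsilon>0$.
\end{lemma}

\begin{proof}
Put $v=(\cP-\omega-i\epsilon)^{-1}g$ and $D=\epsilon\|v\|^2=\im\ip{v}{g}$. By
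\eqref{q2},\[
\ip{g}{u_\lambda}=\ip{v}{g}+\ip{v}{r_\lambda}-i\epsilon\ip{v}{u_\lambda}.
\]
Take $\lambda=1/\epsilon$. The last two terms are then $O(D^{1/2})$. Taking
imaginary parts and using \eqref{q3}, we obtain
\begin{equation}\label{key}
D+\Phi(w)+o(1)\le CD^{1/2}.
\end{equation}
Since $\Phi(w)>0$, this bounds $D$ both above and below.
\end{proof}

\begin{thm}\label{thm:ac}
Suppose that $\Omega$ has a sink at every frequency in an interval
$I\subset(0,1)$. Then the absolutely continuous part of $\cP$ has infinite
multiplicity at almost every point of $I$.
\end{thm}

\begin{proof}
The radiating forces depend on $\omega$, so we need Fatou's theorem in a form
which applies to all smooth forces at once. The argument is the one used in
trace class scattering theory \cite[Chapter 6]{Ya}.

Let $\cG=\cH\cap H^2(\Omega)$, with orthonormal basis $(g_l)$. In dimension
three the inclusion $\cG\subset\cH$ is Hilbert--Schmidt, so
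$\sum\|g_l\|^2_{\cH}<\infty$. Represent the absolutely continuous part of $\cP$
as multiplication by $\omega$ on $\int^\oplus\mathfrak h(\omega)\,d\omega$. Let
$\widehat g_l(\omega)$ represent the absolutely continuous component of $g_l$.
For almost every $\omega$ we have $\sum\|\widehat g_l(\omega)\|^2<\infty$, so
$J(\omega)g_l=\widehat g_l(\omega)$ defines a bounded operator
$J(\omega):\cG\to\mathfrak h(\omega)$.

Consider the forms $g\mapsto\epsilon\|(\cP-\omega-i\epsilon)^{-1}g\|^2$ on
$\cG$. Their trace is a Poisson integral of the finite measure obtained by
adding the spectral measures of the $g_l$. So for almost every $\omega$ the
forms are bounded uniformly in $\epsilon$. Apply Fatou's theorem also to the
countably many spectral measures of pairs $(g_l,g_m)$. It follows that, for
almost every $\omega$,
\[
\lim_{\epsilon\downarrow0}\epsilon\|(\cP-\omega-i\epsilon)^{-1}g\|^2
=\pi\|J(\omega)g\|^2\qquad\text{for all }g\in\cG.
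\]
For such $\omega\in I$, Lemma~\ref{lem:res} shows that $J(\omega)$ is injective
on each of the subspaces in Corollary~\ref{cor:rad}. Hence
$\dim\mathfrak h(\omega)=\infty$.
\end{proof}

\section{Viscous dissipation}\label{sec:visc}

For $\nu>0$ and $f\in\cH$, the viscous response to the force $e^{-i\omega t}f$
is $e^{-i\omega t}v$, where
\[
-i\omega v+e\times v-\nu\Delta v+\nabla p=f,\qquad\dive v=0,\qquad\gamma v=0.
\]
Equivalently, $v\in\cH\cap H^1_0(\Omega)$ and
\begin{equation}\label{weak}
\ip{(\cP-\omega)v}{z}-i\nu\ip{\nabla v}{\nabla z}=-i\ip{f}{z}
\qquad\text{for all }z\in\cH\cap H^1_0(\Omega).
\end{equation}
There is a unique solution, by the Lax--Milgram lemma. The rate of dissipation
is
\[
\cD_\nu(f)=\nu\|\nabla v\|^2=\re\ip{f}{v}.
\]

\begin{thm}\label{thm:visc}
Suppose that $\Omega$ has a sink at $\omega$. For every radiating force $g$,
\[
0<\liminf_{\nu\downarrow0}\cD_\nu(g)\le\limsup_{\nu\downarrow0}\cD_\nu(g)
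<\infty.
\]
Consequently the smooth forces $f$ with $\cD_\nu(f)\to0$ form a subspace of
infinite codimension in $\cH\cap\CI(\overline\Omega)$.
\end{thm}

\begin{proof}
Take $\lambda=\nu^{-1/3}$ and $\delta=\nu^{1/2}$. We remove the boundary value
$a=\gamma u_\lambda$, which is tangential, with a corrector of Kato's type
\cite{Ka}. Extend $n\times a$ to a collar, constant along normals. Choose
$\beta\in\CI_c([0,1))$ with $\beta(0)=0$ and $\beta'(0)=1$, and put
\[
\psi=\delta\,\beta\big(\dist(x,\pa\Omega)/\delta\big)\,n\times a,\qquad
z_\nu=\curl\psi.
\]
Then $\dive z_\nu=0$ and $\gamma z_\nu=-n\times(n\times a)=a$. So
$z=u_\lambda-z_\nu$ is admissible in \eqref{weak}.

Since $\delta\lambda\le1$, the boundary estimates in \eqref{q1} give
\[
\|\psi\|_{H^j(\Omega)}\le C\delta^{3/2-j}\lambda^{1/2}=C\nu^{7/12-j/2},
\qquad j=0,1,2.
\]
In particular
\[
\|z_\nu\|_{H^{-1}}\le C\nu^{7/12},\qquad\|z_\nu\|_{L^2}\to0,\qquad
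\|\nabla z\|\le C\nu^{-1/2}.
\]
Now \eqref{weak} with $f=g$, together with \eqref{q2}, gives
\[
\ip{v}{g}+\ip{v}{r_\lambda+Mz_\nu}-i\nu\ip{\nabla v}{\nabla z}=-i\ip{g}{z}.
\]
The second and third terms are $O(\nu^{1/2}\|\nabla v\|)$, because
$\|r_\lambda\|_{H^{-1}}\le C\nu^{1/2}$. Taking real parts, we obtain
\eqref{key} with $D=\cD_\nu(g)$. This proves the two bounds.

The last assertion follows from Corollary~\ref{cor:rad}, since $\cD_\nu^{1/2}$
is a seminorm.
\end{proof}

\section{Containers with sinks}\label{sec:ex}

\subsection{Periodic rays}

Consider a closed polygon with distinct vertices on $\pa\Omega$. Suppose that
its open edges lie in $\Omega$, make the angle $\arcsin\omega$ with the
vertical, and meet $\pa\Omega$ transversally. Each edge has a null covector
$\xi$, unique up to a scalar, with $G\xi$ parallel to the edge. We call the
polygon a \emph{periodic ray} if at each vertex the two covectors $\xi_1,\xi_2$
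are independent and $n$ lies in their span.

Write $n=c_1\xi_1+c_2\xi_2$. Transversality gives
$c_1c_2\,\xi_1\cdot G\xi_2\neq0$, and hence $Q(n)\ne0$. The two null covectors
on the line $\xi_1+\RR n$ are $\xi_1$ and $-(c_2/c_1)\xi_2$. So an oriented
periodic ray defines a periodic orbit of $b$ in $S^*\pa\Omega$, consisting of
regular points.

After one circuit the covector is multiplied by a number $\mu>0$. Reversing
the orientation replaces $\mu$ by $\mu^{-1}$. Tilting the normal at one vertex
within the span of $\xi_1$ and $\xi_2$ preserves the periodic ray. It changes
$c_2/c_1$, and so changes $\mu$.

\begin{lemma}\label{lem:attr}
Let $\cA\subset S^*\pa\Omega$ be a nonempty compact $b$-invariant set of
regular points. Suppose that, for some $j$, we have $|b^j(\rho)|>|\rho|$ over
$\cA$, and $\dist(b^j(\rho),\cA)\le\frac12\dist(\rho,\cA)$ near $\cA$. Then
$\Omega$ has a sink at $\omega$.
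\end{lemma}

\begin{proof}
The function $\varrho=\sum_{i=0}^{j-1}2^{i/j}\dist(b^i(\cdot),\cA)$ satisfies
$\varrho\circ b\le2^{-1/j}\varrho$ near $\cA$. Take for $\cU$ the cone over
$\{\varrho<\epsilon\}$, with $\epsilon$ small.
\end{proof}

\subsection{Generic containers}

The next lemma is in the spirit of Franks' lemma. It rests on the structure of
the linearization at a radial point described in \cite[Section 2]{HMV}.

\begin{lemma}\label{lem:lens}
If $\Omega$ has a periodic ray at the frequency $\omega$, then there are smooth
domains arbitrarily $C^1$ close to $\Omega$ which have a sink at $\omega$.
\end{lemma}

\begin{proof}
After a small tilt at one vertex, and a choice of orientation, we may assume
that $\mu>1$. The map $b$ preserves $\xi'\cdot dx$. So the linearized return
map on $S^*\pa\Omega$ preserves the contact plane. It has determinant
$\mu^{-1}$ on that plane, and acts on the quotient by $\mu^{-1}$.

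It suffices to make the trace on the contact plane vanish. The eigenvalues are
then $\mu^{-1}$ and $\pm i\mu^{-1/2}$, and Lemma~\ref{lem:attr} applies to the
orbit, with $j$ a large multiple of the period.

Let $v$ be tangential coordinates centred at a vertex, let $H$ be any quadratic
form, and let $\kappa$ be a cutoff equal to $1$ near $0$. Displace the boundary
normally by $\frac12\kappa(v/r)H(v,v)$. This perturbation is $O(r)$ in $C^1$.
For small $r$ it preserves the periodic ray and $\mu$.

The reflection at this vertex is $\xi^-=\xi^++sn$, with $s\ne0$. To first order
the perturbation changes $n$ by $-H\delta x$. So it inserts the shear
\[
(\delta x,\delta\xi')\longmapsto(\delta x,\delta\xi'-sH\delta x)
\]
into the linearization. On the contact plane at the $i$th vertex this shear is
$1+t_iS_i$. Here $t_i\in\RR$ is at our disposal, and $S_i$ has rank one, with
kernel and range both equal to the vertical line $\{\delta x=0\}$.

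Let $D_i$ be the differential of $b$ along the edge which ends at the $i$th
vertex. It maps the vertical line to a nonvertical one. Indeed, a nonzero
vertical variation changes the direction of the chord, and hence moves its
endpoint. The trace of $\prod_i(1+t_iS_i)D_i$ is affine in each $t_i$. The
coefficient of $\prod_it_i$ is the trace of $\prod_iS_iD_i$, which is nonzero
by what was just shown. A nonconstant real polynomial which is affine in each
variable has a real zero.
\end{proof}

\begin{prop}\label{prop:generic}
The smooth bounded domains which have a sink at some frequency form an open and
dense set in the $C^1$ topology.
\end{prop}

\begin{proof}
Openness is Lemma~\ref{lem:sink}(1). By Lemma~\ref{lem:lens}, it remains to
create a periodic ray by a $C^1$ small perturbation. We place it in a shallow
niche in a vertical part of the wall.

Let $\alpha>0$ be small. Put $\omega=\sin\alpha$, $a=\tan\alpha$, and
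$m_\pm=(\cos\alpha,\pm\sin\alpha)\in\RR^2$. Consider the quadrilateral with
successive vertices
\[
(0,0,1),\qquad(am_+,0),\qquad(0,0,-1),\qquad(am_-,0).
\]
Its edges make the angle $\alpha$ with the vertical. The upper edges have the
covectors $(m_\pm,a)$, and the lower edges have the covectors $(m_\pm,-a)$.

Choose a smooth even function $h_0$ on $[-1,1]$ with $h_0''<0$ and
\[
h_0(1)=0,\qquad h_0(0)=(1+\tfrac12a^2)\sin\alpha,\qquad
h_0'(1)=-(1+a^2)\sin\alpha.
\]
This is possible because $0<h_0(0)<|h_0'(1)|$. On the rectangle
$|x_2|\le a\sin\alpha$, $|x_3|\le1$, put
\[
h(x_2,x_3)=h_0(x_3)-\frac{x_2^2}{2\sin\alpha}.
\]
The graph $x_1=h$ passes through the four vertices. Its normal at $(am_\pm,0)$
is parallel to $(m_\pm,0)$. Its normal at $(0,0,\pm1)$ is parallel to
$(m_++m_-,\pm2a)$. In each case the normal lies in the span of the two edge
covectors. Since $h$ is strictly concave, the open edges lie in $\{x_1<h\}$ and
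are transversal at their ends. So the quadrilateral is a periodic ray.

Both summands of $h$ are $O(\alpha)$ in $C^1$ on the rectangle. Extend them to
$\RR$ with derivatives $O(\alpha)$, and multiply the sum by a fixed cutoff.
This extends $h$ to $\CI_c(\RR^2)$, with support in a fixed disc and
$\|h\|_{C^1}=O(\alpha)$.

Now translate a given domain so that $x_1$ attains its maximum on
$\overline\Omega$ at the origin. Near the origin $\Omega=\{x_1<h_1(y)\}$, where
$y=(x_2,x_3)$ and $h_1=O(|y|^2)$. Let $\kappa\in\CI_c(\RR^2)$ equal $1$ near
the disc, and replace $h_1$ by
\[
(1-\kappa(y/r))\,h_1(y)+r\,h(y/r).
\]
The change is $O(r+\alpha)$ in $C^1$. For small $r$, the new domain has the
quadrilateral, dilated by $r$, as a periodic ray.
\end{proof}

\subsection{Bodies of revolution}

\begin{lemma}\label{lem:rev}
Let $\Omega$ be invariant under rotation about the $x_3$ axis. Suppose that it
has a periodic ray lying in a plane through the axis, with no vertex on the
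axis, and with $\mu\ne1$. Then $\Omega$ has a sink at that frequency.
\end{lemma}

\begin{proof}
Orient the ray so that $\mu>1$. The map $b$ commutes with rotations, and it
conserves the angular momentum $\ell=x_1\xi_2-x_2\xi_1$. Let $\sigma$ be a
coordinate along the meridian near a vertex, with dual variable $\xi_\sigma$.
Then $(\sigma,\ell/\xi_\sigma)$ are local coordinates on the quotient of
$S^*\pa\Omega$ by rotations, and the ray gives a fixed point of the return map.

To first order, the return map multiplies $\ell/\xi_\sigma$ by $\mu^{-1}$. On
the invariant curve $\ell=0$ it preserves $\xi_\sigma\,d\sigma$, so its
derivative along that curve is also $\mu^{-1}$. Both eigenvalues thus equal
$\mu^{-1}$. Apply Lemma~\ref{lem:attr} to the union of the rotated orbits.
\end{proof}

The ray in the next proposition is the equatorial attractor of \cite{RGV}.

\begin{prop}\label{prop:shell}
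For each $0<\eta<1$ there is $\epsilon>0$ such that the shell $\{\eta<|x|<1\}$
has a sink at every frequency $\omega$ with
$0<\omega-\frac12\sqrt{1-\eta}<\epsilon$.
\end{prop}

\begin{proof}
Write $\omega=\sin\alpha$, and use coordinates $(r,z)$ in a meridian
half-plane. Rays are the level lines of $r\cos\alpha\pm z\sin\alpha$. At
latitude $\varphi$ on the circle of radius $R$, these functions equal
$R\cos(\varphi\mp\alpha)$.

Start on the outer circle at a small latitude $\varphi$. The two chords from
this point end on the outer circle, at the latitudes $\pm2\alpha-\varphi$. The
two reflected chords meet on the inner circle, at latitude $\varphi_1$, when
\begin{equation}\label{shell}
\eta\cos(\varphi_1+\alpha)=\cos(3\alpha-\varphi),\qquad
\eta\cos(\varphi_1-\alpha)=\cos(3\alpha+\varphi).
\end{equation}
Adding and subtracting, we find that this is equivalent to
\[
\cos\varphi_1=a_-\cos\varphi,\qquad\sin\varphi_1=-a_+\sin\varphi,\qquad
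a_\pm=\frac{2\cos2\alpha\pm1}{\eta}.
\]

Define $\alpha_0\in(0,\pi/6)$ by $\sin\alpha_0=\frac12\sqrt{1-\eta}$. At
$\alpha_0$ we have $a_-=1<a_+$, and $\varphi=\varphi_1=0$ is a solution. The
resulting rhombus lies in $r\ge\eta$, and it is a periodic ray. For $\alpha$
slightly larger than $\alpha_0$ we have $a_-<1$. There is then a nearby
periodic ray, with
\[
\sin^2\varphi=\frac{1-a_-^2}{a_+^2-a_-^2}>0.
\]

Differentiating the two relations in \eqref{shell} gives the derivative of the
return map in the variable $\varphi$:
\[
\mu^{-1}=\frac{\sin(\alpha-\varphi_1)\sin(3\alpha-\varphi)}
{\sin(\alpha+\varphi_1)\sin(3\alpha+\varphi)}.
\]
Its logarithm is $2\varphi(a_+\cot\alpha-\cot3\alpha)+O(\varphi^3)$. This is
nonzero for small $\varphi\neq0$, because $a_+>1$ and $3\alpha<\pi/2$. Now
apply Lemma~\ref{lem:rev}.
\end{proof}

Below, strict convexity means that the boundary has positive curvature.

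\begin{prop}\label{prop:convex}
Among smooth strictly convex bodies of revolution about the $x_3$ axis, those
with a sink at some frequency are open and dense in the $\CI$ topology.
\end{prop}

\begin{proof}
Only density needs proof. Work in the full planar section through the axis, and
let $T$ be its height. A chord from the north pole, at the angle $\alpha$ to
the axis, ends at a depth $t(\alpha)$ which decreases strictly from $T$ to $0$.
Choose $\alpha_0$ with $t(\alpha_0)=T/2$.

Take $x$ near the north pole and $\alpha$ near $\alpha_0$. Follow the two
descending rays from $x$ through one reflection each. They end at points
$y_\pm$ near the south pole. When $x$ is the pole, the points $y_\pm$ are
mirror images. They exchange sides as $\alpha$ passes through $\alpha_0$,
since the reflected lines cross the axis at the depth $2t(\alpha)$.

By continuity, for $x$ near the pole but off the axis, there is $\alpha$ near
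$\alpha_0$ with $y_+=y_-$. This gives an inscribed parallelogram, which is a
periodic ray. Its lowest vertex is off the axis, since otherwise the
parallelogram would be symmetric and $x$ would lie on the axis.

No other vertex lies on the circle of latitude through $x$. So an arbitrarily
$\CI$ small tilt of the meridian at $x$, preserving the symmetry, arranges that
$\mu\ne1$. Apply Lemma~\ref{lem:rev}.
\end{proof}

\subsection{Incompleteness of inertial modes}

Combining Propositions~\ref{prop:generic}, \ref{prop:shell} and
\ref{prop:convex} with Lemma~\ref{lem:sink}(1) and Theorems~\ref{thm:ac} and
\ref{thm:visc}, we obtain the main result.

\begin{thm}\label{thm:main}
There is a set $\mathcal O$ of smooth bounded domains in $\RR^3$ with the
following properties.
\begin{enumerate}
\item $\mathcal O$ is open and dense in the $C^1$ topology.
\item $\mathcal O$ contains every spherical shell, and a $\CI$ open and dense
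set of strictly convex bodies of revolution about the axis of rotation.
\item For each $\Omega\in\mathcal O$ there is a nonempty open interval
$I\subset(0,1)$ on which $\cP$ has absolutely continuous spectrum of infinite
multiplicity. In particular the inertial modes are not complete in $\cH$.
\item At every $\omega\in I$ there are smooth forces whose rate of dissipation
is bounded above and below by positive constants as $\nu\downarrow0$.
\end{enumerate}
\end{thm}

\begin{cor}
Let $\Omega\in\mathcal O$. For all $u_0\in\cH\cap\CI(\overline\Omega)$ outside
a closed subspace of infinite codimension, the solution $u(t)$ of \eqref{euler}
is not almost periodic, and $\|u(t)\|_{H^s}\to\infty$ as $|t|\to\infty$ for
every $s>0$.
\end{cor}

\begin{proof}
Smooth fields are dense in $\cH$. So those with no absolutely continuous
component form a closed subspace of infinite codimension. For any other $u_0$,
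the absolutely continuous component of $u(t)$ has constant nonzero norm and
tends weakly to zero. Hence no sequence $u(t_m)$ with $|t_m|\to\infty$ has a
subsequence converging in $L^2$. Both claims follow, the second by Rellich's
theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} G. Backus and M. Rieutord, \emph{Completeness of inertial modes of
an incompressible inviscid fluid in a corotating ellipsoid}, Phys. Rev. E
\textbf{95} (2017), 053116.

\bibitem{C} Y. Colin de Verdi\`ere, \emph{Spectral theory of pseudodifferential
operators of degree 0 and an application to forced linear waves}, Anal. PDE
\textbf{13} (2020), 1521--1537.

\bibitem{CS} Y. Colin de Verdi\`ere and L. Saint-Raymond, \emph{Attractors for
two-dimensional waves with homogeneous Hamiltonians of degree 0}, Comm. Pure
Appl. Math. \textbf{73} (2020), 421--462.

\bibitem{CV} Y. Colin de Verdi\`ere and J. Vidal, \emph{The spectrum of the
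Poincar\'e operator in an ellipsoid}, arXiv preprint, 2023.

\bibitem{DWZ} S. Dyatlov, J. Wang and M. Zworski, \emph{Mathematics of internal
waves in a 2D aquarium}, Anal. PDE \textbf{18} (2025), 1--92.

\bibitem{DZ} S. Dyatlov and M. Zworski, \emph{Microlocal analysis of forced
waves}, Pure Appl. Anal. \textbf{1} (2019), 359--384.

\bibitem{FRS} F. Faure, N. Roy and J. Sj\"ostrand, \emph{Semi-classical
approach for Anosov diffeomorphisms and Ruelle resonances}, Open Math. J.
\textbf{1} (2008), 35--81.

\bibitem{GZ} J. Galkowski and M. Zworski, \emph{Viscosity limits for
zeroth-order pseudodifferential operators}, Comm. Pure Appl. Math. \textbf{75}
(2022), 1798--1869.

\bibitem{Gr} H. P. Greenspan, \emph{The theory of rotating fluids}, Cambridge
University Press, 1968.

\bibitem{HMV} A. Hassell, R. Melrose and A. Vasy, \emph{Microlocal propagation
near radial points and scattering for symbolic potentials of order zero}, Anal.
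PDE \textbf{1} (2008), 127--196.

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential
operators III, IV}, Springer, 1985.

\bibitem{IJW} D. J. Ivers, A. Jackson and D. Winch, \emph{Enumeration,
orthogonality and completeness of the incompressible Coriolis modes in a
sphere}, J. Fluid Mech. \textbf{766} (2015), 468--498.

\bibitem{Ka} T. Kato, \emph{Remarks on zero viscosity limit for nonstationary
Navier--Stokes flows with boundary}, in: Seminar on nonlinear partial
differential equations, Springer, 1984, 85--98.

\bibitem{Me} R. Melrose, \emph{Spectral and scattering theory for the Laplacian
on asymptotically Euclidian spaces}, in: Spectral and scattering theory (Sanda,
1992), Dekker, 1994, 85--130.

\bibitem{Og} G. I. Ogilvie, \emph{Wave attractors and the asymptotic
dissipation rate of tidal disturbances}, J. Fluid Mech. \textbf{543} (2005),
19--44.

\bibitem{Ra} J. V. Ralston, \emph{On stationary modes in inviscid rotating
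fluids}, J. Math. Anal. Appl. \textbf{44} (1973), 366--383.

\bibitem{RGV} M. Rieutord, B. Georgeot and L. Valdettaro, \emph{Inertial waves
in a rotating spherical shell: attractors and asymptotic spectrum}, J. Fluid
Mech. \textbf{435} (2001), 103--144.

\bibitem{SR} K. Stewartson and J. A. Rickard, \emph{Pathological oscillations
of a rotating fluid}, J. Fluid Mech. \textbf{35} (1969), 759--773.

\bibitem{Tr} S. D. Troitskaya, \emph{On non-almost-periodicity of solutions of
the Sobolev problem in domains with edges}, Russian Acad. Sci. Izv. Math.
\textbf{45} (1995).

\bibitem{Ya} D. R. Yafaev, \emph{Mathematical scattering theory: general
theory}, American Mathematical Society, 1992.

\end{thebibliography}

\end{document}
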